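\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}

\title[A noncommutative Akcoglu theorem]{A noncommutative Akcoglu theorem and maximal ergodic inequalities on arbitrary von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the maximal ergodic inequality for every positive contraction on the noncommutative $L^p$-space of an arbitrary von Neumann algebra, where $1<p<\infty$.
This settles the problem of extending Akcoglu's theorem of 1975 to the noncommutative setting.
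Our constant is the best possible for $p\ge2$, and it has the optimal order as $p\to1$.
We deduce the individual ergodic theorem for positive contractions, remove the modular commutation hypothesis from the maximal inequality of Junge and Xu, and sharpen Lance's maximal lemma.
\end{abstract}

\maketitle

\section{Introduction}

Our goal is the theorem below, in which $A_n(T):=n^{-1}(1+T+\cdots+T^{n-1})$ denotes the $n$th ergodic average of a linear map $T$.
\begin{theorem*}
Let $M$ be a von Neumann algebra, let $1<p<\infty$, and let $T$ be a positive contraction on $L^p(M)$.
Put $q:=p/(p-1)$, and put $C_p:=q$ if $p\ge2$ and $C_p:=q\lceil q\rceil$ if $p<2$.
\begin{enumerate}
\item[(1)] For every $x\in L^p(M)^+$ there is $a\in L^p(M)^+$ such that $\|a\|_p\le C_p\|x\|_p$ and $A_n(T)x\le a$ for all $n\ge1$.
\item[(2)] For every $x\in L^p(M)^{sa}$ there are a $T$-invariant $\hat x\in L^p(M)^{sa}$, an element $b\in L^p(M)^+$, and positive numbers $\varepsilon_n\to0$ such that $-\varepsilon_nb\le A_n(T)x-\hat x\le\varepsilon_nb$ for all $n\ge1$.
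\item[(3)] If $M$ has a faithful normal semi-finite trace $\tau$, then $A_n(T)x$ converges bilaterally almost uniformly for every $x\in L^p(M,\tau)$.
\end{enumerate}
\end{theorem*}
\noindent Here $L^p(M)$ is Haagerup's $L^p$-space, identified in (3) with the tracial one.
Positivity means only that $T$ preserves the positive cone.
We assume neither complete positivity nor boundedness for any other exponent.
A sequence $x_n$ converges to $x$ \emph{bilaterally almost uniformly} if for each $\varepsilon>0$ there is a projection $e\in M$ with $\tau(1-e)<\varepsilon$ and $\|e(x_n-x)e\|_\infty\to0$.
In the customary notation, (1) reads $\|\sup_n^+A_n(T)x\|_p\le C_p\|x\|_p$.

For commutative $M$ this is the theorem of Akcoglu \cite{Akc75}, whose proof dilates $T$ to a positive isometry; see also \cite{AS77}.
Individual ergodic theory on von Neumann algebras began with Lance \cite{Lan76} and Yeadon \cite{Yea77}.
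Junge and Xu \cite{JX07} proved the maximal inequality in $L^p$ by interpolation, for positive maps which are contractive on both $L^1(M)$ and $M$.
In the absence of a trace, they require in addition that the map commutes with a modular automorphism group; see also \cite{HJX10}.
For a contraction on a single $L^p$-space there is nothing to interpolate, and Akcoglu's method is not available either, since Junge and Le Merdy \cite{JLM07} found completely positive contractions without an isometric dilation.
Whether Akcoglu's theorem nevertheless survives is the problem studied by Hong, Ray, and Wang \cite{HRW23}.
On semi-finite algebras, they proved it for the strongly closed convex hull of the positive Lamperti contractions and for the concrete examples of \cite{JLM07}, and left the general case open.
To the best of our knowledge, (1) was not previously known for any value of $p$, even for matrix algebras with a constant independent of the size.

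The constant $C_p$ cannot be lowered when $p\ge2$.
Indeed, for the right shift on $\ell^p$, the statement (1) contains Hardy's inequality, whose best constant is $q$ by \cite[Theorem 326]{HLP52}.
As $p\to1$, the constant has order $(p-1)^{-2}$, and this order is already optimal for the maps considered in \cite[Theorem 4.1]{JX07}.

Our proof has some resemblance to Choi's solution \cite{Cho25} of Haagerup's problem on hereditary sets of positive functionals.
There, as here, a majorant has to be found in an ordered space which is not a lattice.
Building on \cite{Haa75}, Choi suppresses large elements by operator monotone functions, compares nonlinear functions with affine ones, and lets the reference functional vary with the index.
We proceed as follows.
A positive Hahn-Banach separation turns (1) into a norm estimate for the first term of a decreasing chain $v_j$ in $L^q(M)^+$.
We compare the function $\|\cdot\|_q^q$ with its affine minorant at a different reference point $v_j$ for each $j$, after which the contractivity of $T$ makes the estimate telescope.
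It remains to find one majorant for all the slopes $v_j^{q-1}$.
For $q\le2$, suppression provides it immediately.
For $q>2$ the slopes are no longer ordered, so we first suppress the chain into $L^m(M)$ for an integer $m$, and then bound the linear term of a polynomial by Markov's inequality.
This last step, which has no counterpart in \cite{Cho25}, is responsible for the optimal order of the constant.

Since no trace is involved, the theorem applies to Markov maps that do not commute with the modular group.
The majorant can then be brought back from $L^p(M)$ to $M$ by suppressing commutant Radon-Nikodym derivatives, as in \cite{Cho25}.
\begin{corollary*}
Let $\varphi$ be a faithful normal state on $M$ with density $D\in L^1(M)$, and let $\Phi:M\to M$ be a positive linear map such that $\Phi(1)\le1$ and $\varphi\circ\Phi\le\varphi$.
Let $x\in M^+$.
\begin{enumerate}
\item[(i)] For $1<p<\infty$ there is $a\in L^p(M)^+$ such that
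\[\|a\|_p\le C_p\|D^{\frac1{2p}}xD^{\frac1{2p}}\|_p,\qquad D^{\frac1{2p}}(A_n(\Phi)x)D^{\frac1{2p}}\le a\quad\text{for all }n\ge1.\]
\item[(ii)] If $\|x\|\le1$ and $\varepsilon:=\varphi(x)>0$, then there is $y\in M^+$ such that
\[\|y\|\le2,\qquad\varphi(y)\le6\varepsilon(2+\log\varepsilon^{-1})^2,\qquad A_n(\Phi)x\le y\quad\text{for all }n\ge1.\]
\end{enumerate}
\end{corollary*}
\noindent Part (i) is the non-tracial maximal inequality of \cite{JX07} with the commutation hypothesis deleted.
Part (ii) improves the maximal lemma of \cite{Lan76}, where the bound on $\varphi(y)$ has order $\varepsilon^{\frac12}$.

Section 2 collects the separation and suppression tools, which are essentially known.
Section 3 begins with the estimate for monotone chains, continues with the proofs of the above results, and ends with the commutative case.

\section{Preliminaries}

\subsection{Positive separation in noncommutative $L^p$-spaces}

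Throughout, $p$ and $q$ are conjugate exponents in $(1,\infty)$.
We use the following standard facts, for which we refer to \cite{Ter81} and \cite{HJX10}.
The spaces $L^r(M)$ lie in the $*$-algebra of measurable operators affiliated with the continuous core of $M$, and they inherit its order.
There is a positive linear functional $\tr$ on $L^1(M)$ such that $\|x\|_r^r=\tr(|x|^r)$.
If $x\in L^r(M)^+$ and $\alpha>0$, then $x^\alpha\in L^{r/\alpha}(M)^+$ and $\|x^\alpha\|_{r/\alpha}=\|x\|_r^\alpha$.
H\"older's inequality holds, and the pairing $\tr(xy)=\tr(yx)$ identifies $L^q(M)$ isometrically with the dual of $L^p(M)$.
In particular, $L^p(M)$ is reflexive.
The cones $L^p(M)^+$ and $L^q(M)^+$ are dual to each other, so they are weakly closed, and the adjoint of a positive contraction is a positive contraction.
The norms are increasing on the positive cones.
The same pairing identifies $L^1(M)$ with $M_*$ as ordered Banach spaces.
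If $\tau$ is a faithful normal semi-finite trace on $M$, then $L^p(M)$ is isometrically order isomorphic to $L^p(M,\tau)$.

The next lemma is the duality for maximal norms of \cite{Jun02} and \cite{JX07}.
We include the separation argument in order to keep track of the constant.
\begin{lemma}\label{separation}
Let $(x_i)_{i\in I}$ be a family in $L^p(M)^+$, and let $C\ge0$.
Suppose that
\[\sum_i\tr(x_iy_i)\le C\Bigl\|\sum_iy_i\Bigr\|_q\]
for every finitely supported family $(y_i)_{i\in I}$ in $L^q(M)^+$.
Then there is $a\in L^p(M)^+$ such that $\|a\|_p\le C$ and $x_i\le a$ for all $i$.
\end{lemma}
\begin{proof}
The set $B:=\{a\in L^p(M)^+:\|a\|_p\le C\}$ is weakly compact, and each condition $x_i\le a$ defines a weakly closed subset of it.
Hence we may assume that $I$ is finite.
The convex set
\[F:=\{(z_i)\in(L^p(M)^{sa})^I:\text{there is $a\in B$ such that $z_i\le a$ for all $i$}\}\]
is the sum of a weakly compact set and a weakly closed cone, so it is weakly closed.
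If $(x_i)\notin F$, then the Hahn-Banach theorem gives $y_i\in L^q(M)^{sa}$ with
\[\sum_i\tr(x_iy_i)>\sup_{(z_i)\in F}\sum_i\tr(z_iy_i).\]
Since $F$ is stable under subtraction of positive families and the supremum is finite, every $y_i$ is positive.
The supremum therefore equals $\sup_{a\in B}\tr(a\sum_iy_i)=C\|\sum_iy_i\|_q$, contrary to the assumption.
\end{proof}

\subsection{Suppression of operators and functionals}

The following functions are those of \cite{Haa75} and \cite{Cho25}.
\begin{definition}
For $\delta>0$ and $t\ge0$, we write $f_\delta(t):=t(1+\delta t)^{-1}$.
\end{definition}
\noindent Since $\delta f_\delta(t)=1-(1+\delta t)^{-1}$ and inversion reverses the order, we have $f_\delta(a)\le f_\delta(b)$ for measurable operators $0\le a\le b$.
A single $f_\delta$ does not respect the scale of Haagerup's spaces, so in that setting we average over the parameter.
This gives the L\"owner-Heinz inequality.
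\begin{lemma}\label{suppression}
Let $1\le r<\infty$ and $0<\alpha\le1$.
If $0\le a\le b$ in $L^r(M)$, then $a^\alpha\le b^\alpha$ in $L^{r/\alpha}(M)$.
\end{lemma}
\begin{proof}
For $\alpha<1$ we have
\[t^\alpha=\frac{\sin\pi\alpha}\pi\int_0^\infty f_\delta(t)\,\delta^{-\alpha}\,d\delta,\qquad t\ge0.\]
Integrating $f_\delta(a)\le f_\delta(b)$, we get $\langle a^\alpha\xi,\xi\rangle\le\langle b^\alpha\xi,\xi\rangle$ for all $\xi$ in the intersection of the domains of $a^\alpha$ and $b^\alpha$.
This intersection is a core for $b^\alpha-a^\alpha$.
\end{proof}

Functionals are suppressed in a commutant.
Let $\psi\in M_*^+$, with Gelfand-Naimark-Segal representation $\pi$ and cyclic vector $\Omega$.
Following \cite{Cho25}, we call
\[\theta:\pi(M)'\to M_*,\qquad\theta(h)(x):=\langle h\pi(x)\Omega,\Omega\rangle\]
the \emph{commutant Radon-Nikodym map} of $\psi$.
It is an order isomorphism from the self-adjoint part of $\pi(M)'$ onto the space of those $\omega\in M_*^{sa}$ for which $-C\psi\le\omega\le C\psi$ for some $C>0$; see \cite[IV.3]{Tak02}.
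If $\psi$ is faithful with density $D$, then we can take $\Omega=D^{\frac12}\in L^2(M)$, and the commutant consists of the right multiplications.
Thus
\begin{equation}\label{embedding}
y\mapsto D^{\frac12}yD^{\frac12}
\end{equation}
is an order isomorphism from $M^{sa}$ onto the space of self-adjoint elements of $L^1(M)$ lying between $-CD$ and $CD$ for some $C>0$.

The functional $\rho'$ below is the parallel sum of $\varphi$ and $\rho$, in the spirit of \cite{AD69}.
\begin{lemma}\label{functional}
For $\varphi,\rho\in M_*^+$ there is $\rho'\in M_*^+$ such that $\rho'\le\varphi$ and $\rho'\le\rho$, and such that $\omega\le2\rho'$ whenever $\omega\in M_*^+$ satisfies $\omega\le\varphi$ and $\omega\le\rho$.
\end{lemma}
\begin{proof}
Let $\theta$ be the commutant Radon-Nikodym map of $\varphi+\rho$, and put $k:=\theta^{-1}(\varphi)$.
Then $0\le k\le1$ and $\theta^{-1}(\rho)=1-k$, so $\rho':=\theta(k(1-k))$ is positive and dominated by both $\varphi$ and $\rho$.
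Given $\omega$ as in the statement and $\eta>0$, put $h:=\theta^{-1}(\omega)$ and $c:=(k+\eta)^{-\frac12}h(k+\eta)^{-\frac12}$.
We have $0\le c\le1$ and $c\le(1-k)(k+\eta)^{-1}$.
The affine estimate $t/2\le f_1(t)$ on $[0,1]$ and the operator monotonicity of $f_1$ give
\[\frac c2\le f_1(c)\le f_1\bigl((1-k)(k+\eta)^{-1}\bigr)=\frac{1-k}{1+\eta}.\]
Hence $h\le2(k+\eta)(1-k)$.
Letting $\eta\to0$ and applying $\theta$, we obtain $\omega\le2\rho'$.
\end{proof}

\subsection{The linear term of a bounded polynomial}

Markov's inequality states that a real polynomial $Q$ of degree at most $m$ with $|Q|\le1$ on $[-1,1]$ satisfies $|Q'|\le m^2$ on $[-1,1]$; see \cite[Section 5.1]{BE95}.
Its use for bounding a first-order quantity is familiar from the polynomial method in complexity theory \cite{NS94}.
We need it in the following form.
\begin{lemma}\label{markov}
If $P$ is a real polynomial of degree at most $m$ with $0\le P\le1$ on $[0,1]$, then $P'(0)\le m^2$.
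\end{lemma}
\begin{proof}
Apply Markov's inequality to $Q(t):=2P((1+t)/2)-1$, for which $Q'(-1)=P'(0)$.
\end{proof}

\section{Proofs of theorems}

Powers with exponent larger than one do not preserve the order.
Along a chain, however, they still have a common majorant of the expected size.

\begin{theorem}\label{chain}
Let $0\le v_1\le\cdots\le v_N$ in $L^q(M)$.
Put $K_q:=1$ if $q\le2$ and $K_q:=\lceil q\rceil$ if $q>2$.
Then there is $z\in L^p(M)^+$ such that $\|z\|_p\le K_q\|v_N\|_q^{q-1}$ and $v_j^{q-1}\le z$ for all $j$.
\end{theorem}
\begin{proof}
If $q\le2$, then $z:=v_N^{q-1}$ works by Lemma \ref{suppression}.

Suppose next that $q=m$ is an integer greater than two.
By Lemma \ref{separation}, we have to show
\begin{equation}\label{integer}
\sum_{j=1}^N\tr(v_j^{m-1}y_j)\le m\|v_N\|_m^{m-1}\Bigl\|\sum_{j=1}^Ny_j\Bigr\|_m,\qquad y_1,\dots,y_N\in L^m(M)^+.
\end{equation}
Put $Y_0:=0$ and $Y_j:=y_1+\cdots+y_j$.
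There is nothing to prove if $v_N=0$ or $Y_N=0$, so by homogeneity we may assume $\|v_N\|_m=\|Y_N\|_m=1$.
For $0\le s\le1$, define
\[a_j(s):=(1-s)v_j+sY_{j-1},\qquad b_j(s):=(1-s)v_j+sY_j,\qquad P(s):=\sum_{j=1}^N\bigl(\tr(b_j(s)^m)-\tr(a_j(s)^m)\bigr).\]
Expanding the powers shows that $P$ is a polynomial of degree at most $m$, and it is real on $[0,1]$.
Since both $v_j$ and $Y_j$ increase with $j$, we have
\[0\le a_1(s)\le b_1(s)\le a_2(s)\le b_2(s)\le\cdots\le a_N(s)\le b_N(s).\]
The norms of these elements increase as well, and therefore
\[0\le P(s)\le\|b_N(s)\|_m^m\le1,\qquad0\le s\le1.\]
On the other hand, $a_j(0)=b_j(0)=v_j$, so the cyclicity of $\tr$ gives
\[P'(0)=m\sum_{j=1}^N\tr\bigl(v_j^{m-1}(Y_j-v_j)-v_j^{m-1}(Y_{j-1}-v_j)\bigr)=m\sum_{j=1}^N\tr(v_j^{m-1}y_j).\]
Now \eqref{integer} follows from Lemma \ref{markov}.

Finally, let $q>2$ be arbitrary.
Put $m:=\lceil q\rceil$, $m':=m/(m-1)$, $\alpha:=q/m$, and $\beta:=m'/p$.
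Then $0<\alpha\le1$, $0<\beta\le1$, and $\alpha(m-1)\beta=q/p=q-1$.
By Lemma \ref{suppression}, the suppressed elements $v_j^\alpha$ form an increasing chain in $L^m(M)^+$.
The integer case gives $w\in L^{m'}(M)^+$ such that
\[\|w\|_{m'}\le m\|v_N\|_q^{\alpha(m-1)},\qquad v_j^{\alpha(m-1)}\le w\quad\text{for all }j.\]
A second application of Lemma \ref{suppression} shows that $z:=w^\beta\in L^p(M)^+$ dominates every $v_j^{q-1}$, and we have $\|z\|_p=\|w\|_{m'}^\beta\le m\|v_N\|_q^{q-1}$.
\end{proof}

Note that $C_p=qK_q$.
The next theorem is part (1) of the main theorem.

\begin{theorem}\label{maximal}
Let $T$ be a positive contraction on $L^p(M)$.
Then
\begin{equation}\label{dual}
\Bigl\|\sum_{n=1}^NA_n(T^*)y_n\Bigr\|_q\le C_p\Bigl\|\sum_{n=1}^Ny_n\Bigr\|_q,\qquad N\ge1,\quad y_1,\dots,y_N\in L^q(M)^+.
\end{equation}
Consequently, for $x\in L^p(M)^+$ there is $a\in L^p(M)^+$ such that $\|a\|_p\le C_p\|x\|_p$ and $A_n(T)x\le a$ for all $n$.
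\end{theorem}
\begin{proof}
For $j\ge0$, define
\[g_j:=\sum_{n=j+1}^N\frac{y_n}n,\qquad v_j:=\sum_{k\ge0}(T^*)^kg_{j+k}.\]
Both vanish for $j\ge N$, so all sums are finite.
Changing the order of summation, we find
\[\sum_{j\ge0}g_j=\sum_{n=1}^Ny_n=:Y,\qquad v_0=\sum_{n=1}^NA_n(T^*)y_n.\]
Since $g_j$ decreases with $j$ and $T^*$ is positive, we have
\[v_0\ge v_1\ge\cdots\ge v_N=0,\qquad v_j=g_j+T^*v_{j+1}.\]

We test the last identity against $v_j^{q-1}$, which is the slope of $q^{-1}\|\cdot\|_q^q$ at $v_j$.
By H\"older's inequality, the contractivity of $T^*$, and Young's inequality,
\begin{align*}
\|v_j\|_q^q&=\tr(v_j^{q-1}g_j)+\tr(v_j^{q-1}\,T^*v_{j+1})\\
&\le\tr(v_j^{q-1}g_j)+\|v_j\|_q^{q-1}\|v_{j+1}\|_q
\le\tr(v_j^{q-1}g_j)+\frac1p\|v_j\|_q^q+\frac1q\|v_{j+1}\|_q^q.
\end{align*}
Thus $\|v_j\|_q^q-\|v_{j+1}\|_q^q\le q\tr(v_j^{q-1}g_j)$, and summation over $j$ gives
\begin{equation}\label{telescope}
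\|v_0\|_q^q\le q\sum_{j=0}^{N-1}\tr(v_j^{q-1}g_j).
\end{equation}
Theorem \ref{chain}, applied to the chain $v_{N-1}\le\cdots\le v_0$, provides $z\in L^p(M)^+$ with $\|z\|_p\le K_q\|v_0\|_q^{q-1}$ and $v_j^{q-1}\le z$ for all $j$.
As every $g_j$ is positive, \eqref{telescope} implies
\[\|v_0\|_q^q\le q\tr(zY)\le qK_q\|v_0\|_q^{q-1}\|Y\|_q.\]
This proves \eqref{dual}.

For $x\in L^p(M)^+$ we now have
\[\sum_{n=1}^N\tr\bigl((A_n(T)x)y_n\bigr)=\tr(xv_0)\le C_p\|x\|_p\Bigl\|\sum_{n=1}^Ny_n\Bigr\|_q,\]
so Lemma \ref{separation} yields the majorant $a$.
\end{proof}

Parts (2) and (3) follow by the usual approximation with coboundaries, as in \cite{JX07}.

\begin{theorem}\label{individual}
Let $T$ be a positive contraction on $L^p(M)$, and let $x\in L^p(M)^{sa}$.
Then there are a $T$-invariant $\hat x\in L^p(M)^{sa}$, an element $b\in L^p(M)^+$, and positive numbers $\varepsilon_n\to0$ such that $\pm(A_n(T)x-\hat x)\le\varepsilon_nb$ for all $n$.
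If $\tau$ is a faithful normal semi-finite trace on $M$, then the ergodic averages of every element of $L^p(M,\tau)$ converge bilaterally almost uniformly.
\end{theorem}
\begin{proof}
Write $A_n:=A_n(T)$.
By the mean ergodic theorem for contractions on reflexive spaces, $A_nx$ converges in norm to a $T$-invariant element $\hat x$, which is self-adjoint.
Since $x-A_nx\in(1-T)L^p(M)^{sa}$, the element $x-\hat x$ belongs to the closure of this space.

Fix $\eta>0$, and write $x-\hat x=y-Ty+r$ with $y,r\in L^p(M)^{sa}$ and $C_p\|r\|_p\le\eta$.
Then
\[A_nx-\hat x=d_n+A_nr,\qquad d_n:=n^{-1}(y-T^ny).\]
Theorem \ref{maximal} gives $a\in L^p(M)^+$ with $\|a\|_p\le\eta$ and $\pm A_nr\le A_n|r|\le a$ for all $n$.
Since $\|d_n\|_p\le2n^{-1}\|y\|_p$ and $p>1$, the series $\sum_n|d_n|^p$ converges in $L^1(M)$.
Choose $N$ so large that $c:=(\sum_{n\ge N}|d_n|^p)^{\frac1p}$ satisfies $\|c\|_p\le\eta$.
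By Lemma \ref{suppression} we have $\pm d_n\le|d_n|\le c$ for $n\ge N$, and hence
\[\pm(A_nx-\hat x)\le a+c\quad\text{for }n\ge N,\qquad\|a+c\|_p\le2\eta.\]

As $\eta$ was arbitrary, there are integers $1<N_1<N_2<\cdots$ and elements $b_k\in L^p(M)^+$ such that $\|b_k\|_p\le4^{-k}$ and $\pm(A_nx-\hat x)\le b_k$ for $n\ge N_k$.
Put $N_0:=1$, and let $b_0\in L^p(M)^+$ be a majorant of all $A_n|x-\hat x|$.
The first assertion holds with $b:=\sum_{k\ge0}2^kb_k$ and $\varepsilon_n:=2^{-k}$ for $N_k\le n<N_{k+1}$.

This assertion involves only the ordered Banach space structure, so it also holds in $L^p(M,\tau)$.
Given an arbitrary $x\in L^p(M,\tau)$, apply it to the real and imaginary parts.
Let $b$ be the sum of the two majorants, let $\varepsilon_n$ be the maximum of the two null sequences, and let $\hat x$ be the norm limit of $A_nx$.
For $\lambda>0$, the spectral projection $e:=1_{[0,\lambda]}(b)\in M$ satisfies
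\[\tau(1-e)\le\lambda^{-p}\|b\|_p^p,\qquad\|e(A_nx-\hat x)e\|_\infty\le2\lambda\varepsilon_n\to0.\]
Taking $\lambda$ large proves the second assertion.
\end{proof}

We turn to the corollary stated in the introduction.
We use the following extension theorem \cite[Theorem 5.1]{HJX10}.
Let $M_1$ and $M_2$ be von Neumann algebras with faithful normal states $\varphi_1$ and $\varphi_2$, whose densities are $D_1$ and $D_2$.
If $\Psi:M_1\to M_2$ is a positive linear map with $\varphi_2\circ\Psi\le C\varphi_1$, then
\[D_1^{\frac1{2p}}xD_1^{\frac1{2p}}\mapsto D_2^{\frac1{2p}}\Psi(x)D_2^{\frac1{2p}},\qquad x\in M_1,\]
extends to a positive linear map $L^p(M_1)\to L^p(M_2)$ of norm at most $\|\Psi(1)\|^{\frac1q}C^{\frac1p}$.
No relation between $\Psi$ and the modular groups is required for this.

\begin{proof}[Proof of the corollary in the introduction]
(i)
The extension theorem turns $\Phi$ into a positive contraction on $L^p(M)$, to which Theorem \ref{maximal} applies.

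(ii)
Choose an integer $q\ge2$ with $\log\varepsilon^{-1}\le q\le2+\log\varepsilon^{-1}$, and let $p$ be its conjugate exponent.
Then $C_p\le q^2$ and $\varepsilon^{\frac1p}=\varepsilon\cdot\varepsilon^{-\frac1q}\le3\varepsilon$.
The extension theorem for the map $\mathbb{C}\to M:\lambda\mapsto\lambda x$ shows that $\|D^{\frac1{2p}}xD^{\frac1{2p}}\|_p\le\varepsilon^{\frac1p}$.
Take $a$ as in (i), and define elements of $L^1(M)^+=M_*^+$ by
\[\rho:=D^{\frac1{2q}}aD^{\frac1{2q}},\qquad\omega_n:=D^{\frac12}(A_n(\Phi)x)D^{\frac12}.\]
By H\"older's inequality, $\|\rho\|_1\le\|a\|_p\le3q^2\varepsilon$.
We have $\omega_n\le\rho$ by (i), and $\omega_n\le\varphi$ because $A_n(\Phi)x\le1$.
The functional $\rho'$ of Lemma \ref{functional} therefore satisfies $\omega_n\le2\rho'\le2\varphi$ for all $n$.
Since \eqref{embedding} is an order isomorphism, there is $y\in M$ with $2\rho'=D^{\frac12}yD^{\frac12}$, and it satisfies $A_n(\Phi)x\le y\le2$ for all $n$.
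Finally, $\varphi(y)=2\|\rho'\|_1\le2\|\rho\|_1\le6q^2\varepsilon$.
\end{proof}

The maximal inequality passes to several parameters and to continuous time.

\begin{corollary}
Let $x\in L^p(M)^+$.
\begin{enumerate}
\item[(1)] If $T_1,\dots,T_d$ are positive contractions on $L^p(M)$, not necessarily commuting, then the elements $A_{n_d}(T_d)\cdots A_{n_1}(T_1)x$ with $n_1,\dots,n_d\ge1$ have a common majorant of norm at most $C_p^d\|x\|_p$.
\item[(2)] If $(T_s)_{s\ge0}$ is a strongly continuous semi-group of positive contractions on $L^p(M)$, then the elements $t^{-1}\int_0^tT_sx\,ds$ with $t>0$ have a common majorant of norm at most $C_p\|x\|_p$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1)
Put $a_0:=x$, and use Theorem \ref{maximal} to choose successively a majorant $a_i$ of all $A_n(T_i)a_{i-1}$ with $\|a_i\|_p\le C_p\|a_{i-1}\|_p$.
Since the averages are positive maps, $a_d$ is the required element.

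(2)
For each integer $k\ge1$, let $a_k$ be a majorant of all $A_n(T_{1/k})x$ with $\|a_k\|_p\le C_p\|x\|_p$, and let $a$ be a weak cluster point of this sequence.
For fixed $t>0$, the Riemann sums $A_{\lceil kt\rceil}(T_{1/k})x$ converge in norm to $t^{-1}\int_0^tT_sx\,ds$ as $k\to\infty$.
The limit is dominated by $a$ because the positive cone is weakly closed.
\end{proof}

We close with the commutative case, where Theorem \ref{chain} is not needed.
The argument then recovers Akcoglu's inequality, with its sharp constant, without any dilation.

\begin{corollary}
If $M$ is commutative, then Theorem \ref{maximal} holds with $q$ in place of $C_p$ for all $1<p<\infty$.
\end{corollary}
\begin{proof}
In the proof of Theorem \ref{maximal}, the inequality $v_j\le v_0$ now implies $v_j^{q-1}\le v_0^{q-1}$ for every $q>1$.
Hence \eqref{telescope} gives $\|v_0\|_q^q\le q\tr(v_0^{q-1}Y)\le q\|v_0\|_q^{q-1}\|Y\|_q$, and the rest of that proof is unchanged.
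\end{proof}

\end{document}
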